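\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[top=3cm,bottom=3cm,left=3.3cm,right=3.3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{The Choquet--Deny theorem and mixing of random walks on connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected locally compact second countable group. We show that bounded continuous harmonic functions are constant for all adapted random walks on $G$ if and only if every commutator of $G$ has a relatively compact conjugacy class. In this case, all adapted aperiodic walks are mixing. In particular, the Choquet--Deny theorem fails on every simply connected nilpotent Lie group of class at least $3$. We also construct a fully supported walk on the affine group of the line which is ergodic but not mixing. This answers the complete mixing problem in the negative.
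\end{abstract}

\section{Introduction}

This note is about the way a random walk on a group forgets its starting point. On an abelian group, Choquet--Deny \cite{CD} proved that it always does so on average, unless it is trapped in a proper closed subgroup. The countable groups with this property were determined by Frisch--Hartman--Tamuz--Vahidi Ferdowsi \cite{FHTV}. We determine the connected ones, and we decide whether a walk that forgets on average must also forget at fixed large times. Let us begin with what is known.

All topological groups below are locally compact and second countable. Let $\mu$ be a Borel probability measure on such a group $G$, and let $\mu^n$ be its $n$-th convolution power. We write $\norm{\cdot}$ for the total variation norm, and $L^1_0(G)$ for the space of absolutely continuous signed measures $\phi$ with $\phi(G)=0$.

\begin{definition*}
The measure $\mu$ is \emph{adapted} if its support generates a dense subgroup, \emph{aperiodic} if its support lies in no coset of a proper closed normal subgroup, and \emph{spread out} if some $\mu^n$ is not singular with the Haar measure. A function $h$ on $G$ is \emph{harmonic} if it is bounded, continuous, and satisfies $h(g)=\int h(gx)\,d\mu(x)$ for all $g$. We call $\mu$ \emph{Liouville} if all harmonic functions are constant.
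\end{definition*}

Liouville measures are also called \emph{ergodic}. They are characterized by the convergence
\begin{equation}\label{ces}
\Big\lVert\frac1n\sum_{k=0}^{n-1}\phi*\mu^k\Big\rVert\underset{n\to+\infty}{\longrightarrow}0\qquad\text{for all }\phi\in L^1_0(G).
\end{equation}
One says that $\mu$ is \emph{mixing} if $\norm{\phi*\mu^n}\to0$ for all $\phi\in L^1_0(G)$, see \cite{Ros}.

For spread out measures on a connected group, the picture is complete: they are all Liouville exactly when the group has polynomial growth \cite{Aze,Gui,Jaw95}. Arbitrary measures are much less understood, even on nilpotent groups.

\begin{theorem*}[\cite{Aze,Gui,Joh}]
An adapted probability measure $\mu$ on a connected nilpotent Lie group $G$ is Liouville in each of the following cases: $G$ has class at most $2$; $\mu$ is spread out; $\mu$ has a finite moment of some positive order.
\end{theorem*}

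Another proof under moment conditions is given in \cite{BB}. Whether the conclusion holds with no extra assumption is recorded as an open question by Johnson \cite{Joh} and by Jaworski--Raja \cite{JR}. A positive answer was published by Raugi \cite{Rau}, but our first result shows that this statement is false in general.

\begin{theorem}[Connected Choquet--Deny groups]\label{TH1}
Let $G$ be a connected locally compact second countable group. The following are equivalent.
\begin{itemize}
\item[(i)] Every adapted probability measure on $G$ is Liouville.
\item[(ii)] Every adapted aperiodic probability measure on $G$ is mixing.
\item[(iii)] For all $x,y\in G$, the conjugacy class of $xyx^{-1}y^{-1}$ is relatively compact.
\end{itemize}
When these conditions fail, $G$ carries a probability measure with full support which is not Liouville.
\end{theorem}

In a simply connected nilpotent Lie group, conjugation is polynomial, so only central elements have a relatively compact conjugacy class. Hence \emph{such a group satisfies (i) if and only if its class is at most $2$}. Similarly, the motion group $SO(n)\ltimes\R^n$ satisfies (i) if and only if $n\le2$.

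\bigskip

One may also ask, for a single measure, whether aperiodicity is enough to remove the average from (\ref{ces}). This is the \emph{complete mixing problem}, see \cite{LW,Jaw04}. The main positive results are as follows.

\begin{theorem*}[\cite{Gla,Jaw04}]
An aperiodic Liouville measure on $G$ is mixing if it is spread out, or if the identity of $G$ has a basis of conjugation-invariant neighbourhoods.
\end{theorem*}

We show that the general answer is negative, already for a connected Lie group of dimension $2$. Note that a measure with full support is adapted and aperiodic.

\begin{theorem}[Ergodicity without mixing]\label{TH2}
Let $G$ be the group of maps $t\mapsto at+b$ with $a>0$, $b\in\R$. For every compact set $Q\subseteq G$ and every $\varepsilon>0$, there is a Liouville probability measure $\mu$ on $G$ with full support such that
$$\norm{\phi*\mu^n}\ge(1-\varepsilon)\norm{\phi}$$
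for all $n\geq0$ and all finite signed measures $\phi$ carried by $Q$.
\end{theorem}

Our starting point is the argument by which B\'enard \cite{Ben}, following Foguel \cite{Fog}, removes Ces\`aro averages for walks on homogeneous spaces. If each step of a walk may or may not contain a given move, then the number of moves is binomial, and one more move cannot be detected. We apply this to the exchange of two consecutive steps, a move which also underlies the known case of class $2$. Under (iii), the effects of these exchanges stay in compact sets, so many of them are nearly equal and the binomial argument applies.

When (iii) fails, we build a walk whose large steps make every exchange visible. The use of record times and of ``switching'' elements for this purpose comes from \cite{FHTV}, see also \cite{EK}. The new point is to give the steps a non-atomic law. The relevant words then have no repeated letter, and the only identities such words can satisfy come from commutativity. Theorem \ref{TH2} combines records with the F\o lner set construction of Kaimanovich--Vershik \cite{KV} and Rosenblatt \cite{Ros}, and again uses a random number of moves to hide a time lag.

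\section{Proof of Theorem \ref{TH1}}

We denote by $X_1,X_2,\dots$ independent variables of law $\mu$, and set $S_n=X_1\cdots X_n$ and $Pf(g)=\int f(gx)\,d\mu(x)$. If $h$ is harmonic, then $h(gS_n)$ is a bounded martingale, so $h(g)=\E\lim_n h(gS_n)$.

A bounded function $h$ is called \emph{regular} if $\sup_g|h(ag)-h(g)|\to0$ as $a\to e$. Left translates of regular harmonic functions are regular and harmonic. On a connected Lie group, $d$ denotes a \emph{right-invariant} Riemannian distance. Its closed balls are compact. The first lemma is standard.

\begin{lemma}\label{std}
\begin{itemize}
\item[(a)] If all regular harmonic functions are constant, then $\mu$ is Liouville. On a connected Lie group, it is enough to consider $d$-Lipschitz ones.
\item[(b)] The measure $\mu$ is Liouville if and only if (\ref{ces}) holds. In particular, mixing measures are Liouville.
\item[(c)] If $\mu\otimes\delta_1$ is Liouville on $G\times\Z$, then $\mu$ is mixing.
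\end{itemize}
\end{lemma}

\begin{proof}
Let $dx$ be a right Haar measure, and identify $\psi\in C_c(G)$ with $\psi\,dx$. For a bounded Borel function $f$, set $f_\psi(g)=\int\psi(x)f(xg)\,dx$. This function is regular, with a modulus depending only on $\psi$ and $\sup|f|$, and it is Lipschitz if $\psi$ is smooth. The operation commutes with $P$. Letting $\psi$ run through an approximate identity gives (a).

For (c), let $\phi\in L^1_0(G)$. There are Borel functions $|f_n|\le1$ such that $\norm{\psi*\phi*\mu^n}=\int(P^nf_n)_\psi\,d\phi$. The functions $(g,i)\mapsto(P^{n-i}f_n)_\psi(g)$, defined for $i\le n$, are uniformly bounded and equicontinuous. Their subsequential limits are harmonic for $\mu\otimes\delta_1$, hence constant. As $\phi(G)=0$, we get $\norm{\psi*\phi*\mu^n}\to0$. This proves (c), because $\psi*\phi$ can be taken arbitrarily close to $\phi$.

The same argument with the functions $(\frac1n\sum_{k<n}P^kf_n)_\psi$ shows that Liouville measures satisfy (\ref{ces}). Conversely, (\ref{ces}) forces $\int h\,d\phi=0$ for every harmonic $h$ and every $\phi\in L^1_0(G)$, so $h$ is constant.
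\end{proof}

We use two classical facts of structure theory. First, a connected group has a compact normal subgroup such that the quotient is a Lie group with no non-trivial compact normal subgroup \cite{MZ}. Second, by theorems of Malcev, a connected Lie group with radical $R$ has a faithful finite-dimensional representation if its Levi subgroups are compact and $[R,R]$ is closed and simply connected \cite[Chapter XVIII]{Hoc}.

\begin{lemma}\label{dich}
Let $G$ be a connected Lie group with no non-trivial compact normal subgroup. Then one of the following holds.
\begin{itemize}
\item[$(\mathbf A)$] There is a closed normal subgroup $V\simeq\R^p$, $p\geq 0$, which contains all commutators and on which conjugation by $G$ preserves a Euclidean norm.
\item[$(\mathbf B)$] There are a continuous representation $\varrho:G\to GL_N(\R)$ and a commutator $u_0\in G$ such that $\{\varrho(tu_0t^{-1}),\ t\in G\}$ is an unbounded set of matrices.
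\end{itemize}
\end{lemma}

\begin{proof}
If the Levi subgroups are not compact, then $G$ maps onto a non-compact simple adjoint group. This linear group contains an element $a$ and a unipotent $u\neq e$ with $aua^{-1}=u^2$. Then $u$ is a commutator and its conjugates $u^{2^n}$ are unbounded, so $(\mathbf B)$ holds.

Assume now that the Levi subgroups are compact. The maximal torus of the nilradical is normal in $G$, hence trivial, so the nilradical is simply connected. Its connected Lie subgroup $[R,R]$ is then closed and simply connected. Thus $G$ has a faithful representation $\varrho$.

Suppose that $(\mathbf B)$ fails. The matrices whose $\varrho(G)$-conjugates are bounded form an algebra. It contains $\varrho([G,G])$, and therefore $d\varrho(\mathfrak g')$, where $\mathfrak g'=[\mathfrak g,\mathfrak g]$. So $\Ad G$ is bounded on $\mathfrak g'$ and preserves a scalar product there. It follows that $[\mathfrak g',\mathfrak g']$ is a compact semisimple ideal of $\mathfrak g$. It generates a compact normal subgroup, so it is zero. Hence $V=\overline{[G,G]}$ is connected and abelian. Its maximal torus is normal in $G$, so $V$ is a vector group. The dense connected Lie subgroup $[G,G]$ must be all of $V$, and $(\mathbf A)$ follows.
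\end{proof}

Case $(\mathbf A)$ is handled by the binomial argument.

\begin{lemma}\label{binom}
Let $G$ be a connected Lie group satisfying $(\mathbf A)$, and let $H$ be $G$ or $G\times\Z$. Then every adapted probability measure $\mu$ on $H$ is Liouville.
\end{lemma}

\begin{proof}
Let $x,y\in\supp\mu$, let $z=xyx^{-1}y^{-1}$, and let $a\in V$ be a conjugate of $z$. We first prove that $h(a)=h(e)$ for every regular harmonic function $h$ with $|h|\le1$.

Let $X_i,Y_i$ have law $\mu$ and let $\epsilon_i$ be uniform in $\{0,1\}$, all these variables being independent. Set
$$Z_i=X_iY_iX_i^{-1}Y_i^{-1},\qquad\Pi_n=Y_1X_1\cdots Y_nX_n,\qquad A_i=\Pi_{i-1}Z_i\Pi_{i-1}^{-1}\in V.$$
The element $Z_i^{\epsilon_i}Y_iX_i$ is $Y_iX_i$ or $X_iY_i$ according to the value of $\epsilon_i$. Hence
\begin{equation}\label{swap}
(Z_1^{\epsilon_1}Y_1X_1)\cdots(Z_n^{\epsilon_n}Y_nX_n)=A_1^{\epsilon_1}\cdots A_n^{\epsilon_n}\,\Pi_n\quad\text{has law }\mu^{2n}.
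\end{equation}

Almost surely, $a$ is a cluster point of $(A_i)$. Indeed, the closure $T$ of the image of $H$ in the orthogonal group of $V$ is connected and abelian, so it is a torus. As squaring is onto in $T$, the image of $\mu^2$ is adapted on $T$. The image of $\Pi_n$ therefore visits every non-empty open subset of $T$ infinitely often. Moreover, $Z_i$ is independent of the past and falls in any given neighbourhood of $z$ with a fixed positive probability. The assertion follows from the conditional Borel--Cantelli lemma.

Fix $m\ge1$ and $\delta>0$. With probability tending to $1$ as $n\to\infty$, there are $m$ indices $i\le n$ for which $A_i$ is within $\delta/m$ of $a$. Condition on all the $X_i,Y_i$ and select $m$ such indices. Since $V$ is abelian,
$$A_1^{\epsilon_1}\cdots A_n^{\epsilon_n}=v\,a^{B}\,v',$$
where $|v|\le\delta$, the sum $B$ of the selected $\epsilon_i$ is binomial with parameters $(m,\frac12)$, and $v'$ depends only on the other $\epsilon_i$. Multiplying on the left by $a$ changes $B$ into $B+1$. Using (\ref{swap}) and letting $n\to\infty$, we obtain
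$$|h(a)-h(e)|\le2\sup_{g\in H,\,|v|\le\delta}|h(vg)-h(g)|+\sum_j|\PP(B=j)-\PP(B=j-1)|.$$
By unimodality the last sum is $2\max_j\PP(B=j)$. Letting $m\to\infty$ and $\delta\to0$ gives $h(a)=h(e)$.

Applying this to left translates of $h$ and to conjugates of $a$, we get $h(ag)=h(g)$ for all $g$. So $h$ is invariant under the closed normal subgroup generated by the commutators of elements of $\supp\mu$. As $\mu$ is adapted, the quotient is abelian. The theorem of Choquet--Deny \cite{CD} shows that $h$ is constant.
\end{proof}

\begin{corollary}\label{cpt}
Let $G$ be connected, and let $K$ be a compact normal subgroup such that $G/K$ is a Lie group satisfying $(\mathbf A)$. Let $H$ be $G$ or $G\times\Z$. Then every adapted probability measure $\mu$ on $H$ is Liouville.
\end{corollary}

\begin{proof}
Let $\mathcal H$ be the Banach space of complex regular harmonic functions. The group $H$ acts on it continuously and isometrically by left translations.

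Let $(\tau,E)$ be an irreducible unitary representation of $K$. Consider the space of regular harmonic maps $F:H\to E$ such that $F(kg)=\tau(k)F(g)$ for $k\in K$. For two such maps, the function
$$q(g)=\E\lim_n\langle F_1(gS_n),F_2(gS_n)\rangle$$
is regular, harmonic and $K$-invariant. By Lemma \ref{binom} it is a constant, which we denote by $(F_1,F_2)$. The conditional expectation of the above limit given $X_1,\dots,X_n$ is $q(gS_n)$, so the limit itself equals $(F_1,F_2)$ almost surely. This Hermitian form is positive definite, because $F(g)=\E\lim F(gS_n)$. A finite orthonormal family of maps has almost surely orthonormal limits in $E$. Our space of maps thus has dimension at most $\dim E$.

This means that every $K$-isotypic component $\mathcal H'$ of $\mathcal H$ is finite-dimensional. Since $G$ is connected, $H$ acts trivially on the discrete dual of $K$, so it preserves $\mathcal H'$. Being bounded, the action of $H$ on the dual of $\mathcal H'$ preserves a Hermitian norm. The linear form $\lambda:h\mapsto h(e)$ satisfies $(g\lambda)(h)=h(g)$, whence $\int g\lambda\,d\mu(g)=\lambda$. By strict convexity, $\lambda$ is fixed by $\supp\mu$, and hence by $H$. So $\mathcal H'$ consists of constants. The isotypic components span a dense subspace of $\mathcal H$, and Lemma \ref{std}(a) concludes.
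\end{proof}

\bigskip

We turn to case $(\mathbf B)$. The walk will be driven by random labels, which will serve again in Section \ref{sec3}. Fix an integer $k_0\ge2$. A \emph{label} is a pair $(\ell,\sigma)$, where $\ell\ge k_0$ is an integer called its \emph{level} and $\sigma\in\{0,1\}^{\N}$. We write $\sigma|_k$ for the first $k$ digits of $\sigma$. Let $(\ell_n,\sigma_n)_{n\ge1}$ be independent labels such that
$$\PP(\ell_n\ge k)=k_0/k\qquad(k\ge k_0),$$
and such that $\sigma_n$ is a sequence of independent fair digits, independent of $\ell_n$. For $k\ge k_0$, let $\mathcal E_k$ be the event that the following hold for every $j\ge k$:
\begin{itemize}
\item one of the first $j^2$ labels has level greater than $j$;
\item the first two labels of level at least $j$ do not both have level $j$;
\item the strings $\sigma_n|_j$, $n\le j^2$, are pairwise distinct and different from $0\cdots0$.
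\end{itemize}
For a given $j$, these conditions fail with probability at most $(1-\frac{k_0}{j+1})^{j^2}\le e^{-j}$, $(j+1)^{-2}$ and $j^42^{-j}$ respectively. Hence
\begin{equation}\label{eta}
1-\PP(\mathcal E_k)\le\eta_k:=\sum_{j\ge k}\big(e^{-j}+(j+1)^{-2}+j^42^{-j}\big),
\end{equation}
where $\eta_k$ does not depend on $k_0$ and tends to $0$.

A finite sequence of labels is \emph{good} if it is an initial segment of a sequence in $\mathcal E_{k_0}$. Initial segments of good sequences are good. If a non-empty good sequence has highest level $k$, then its length is at most $k^2$, the level $k$ occurs exactly once, and its strings $\sigma_n|_k$ are distinct and non-zero.

The next lemma provides the switching elements. Given a family $(g_\alpha)_{\alpha\in I}$ in $G$ and a possibly empty sequence $\mathbf a=(\alpha_1,\dots,\alpha_n)$ in $I$, write $g_{\mathbf a}=g_{\alpha_1}\cdots g_{\alpha_n}$. Call $\mathbf a$ \emph{simple} if its terms are distinct.

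\begin{lemma}\label{gen}
Let $G$ be a connected Lie group satisfying $(\mathbf B)$. There is a sequence $t_n\to\infty$ in $G$ with the following property. For every finite set $I$, there is a dense set of families $(g_\alpha)\in G^I$ such that
$$t_n\,g_{\mathbf a}g_{\mathbf a'}^{-1}\,t_n^{-1}\underset{n\to+\infty}{\longrightarrow}\infty\qquad\text{for all simple sequences }\mathbf a\ne\mathbf a'.$$
\end{lemma}

\begin{proof}
Choose $t_n$ such that $\varrho(t_nu_0t_n^{-1})$ tends to infinity in norm. Then $t_n\to\infty$. Let $\mathcal M$ be the vector space of matrices $M$ for which $\varrho(t_n)M\varrho(t_n)^{-1}$ is bounded. Pass to a subsequence for which $\dim\mathcal M$ is as large as possible. Then these conjugates tend to infinity for every $M\notin\mathcal M$. Also $\varrho(u_0)\notin\mathcal M$.

For simple $\mathbf a\neq\mathbf a'$, the condition $\varrho(g_{\mathbf a}g_{\mathbf a'}^{-1})\in\mathcal M$ defines a closed analytic subset of the connected manifold $G^I$. There are finitely many such subsets, so it is enough to check that each is proper. We do so by solving $g_{\mathbf a}g_{\mathbf a'}^{-1}=u_0$.

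If some index $\alpha$ occurs in only one of the two sequences, take $g_\alpha=u_0^{\pm1}$ and all other elements equal to $e$. Otherwise, there are indices $\alpha,\beta$ such that $\alpha$ precedes $\beta$ in $\mathbf a$ and follows it in $\mathbf a'$. Taking all other elements equal to $e$ leaves $g_\alpha g_\beta g_\alpha^{-1}g_\beta^{-1}$, which can be made equal to $u_0$.
\end{proof}

\begin{lemma}\label{nonL}
A connected Lie group $G$ satisfying $(\mathbf B)$ carries a probability measure with full support which is not Liouville.
\end{lemma}

\begin{proof}
Let $Q$ be the closed ball of radius $1$ around $e$, and let $(O_k)_{k\ge k_0}$ be a basis of non-empty open subsets of $G$.

\medskip
\noindent\emph{Construction.} At stage $k\ge k_0$ we define \emph{cells} $C(j,\beta)$ for $k_0\le j\le k$ and $\beta\in\{0,1\}^k$. They are closed balls of positive radius at most $2^{-k}$. For $j<k$, the cell $C(j,\beta)$ will lie in its \emph{parent} $C(j,\beta|_{k-1})$.

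Suppose the previous stages are done. Let $Y_k$ be the compact set of products $xg_1\cdots g_n$, where $x\in Q$, $0\le n\le k^2$, and each $g_i$ lies in a cell of stage $k-1$. Let $I_k$ be the set of pairs $(j,\beta)$ with $k_0\le j<k$ and $\beta\in\{0,1\}^k$. Thus $Y_{k_0}=Q$ and $I_{k_0}$ is empty.

Choose a family $(g_\alpha)_{\alpha\in I_k}$ as in Lemma \ref{gen}, with each $g_\alpha$ in the interior of the corresponding parent cell. For $n$ large, the element $s_k=t_n$ satisfies
\begin{equation}\label{switch}
d(ys_kg_{\mathbf a},\,y')>3\qquad\text{and}\qquad d(ys_kg_{\mathbf a},\,y's_kg_{\mathbf a'})>3\quad\text{if }\mathbf a\neq\mathbf a',
\end{equation}
for all $y,y'\in Y_k$ and all simple sequences $\mathbf a,\mathbf a'$ in $I_k$. Indeed, $Y_k$ is compact, $t_n\to\infty$, and the second distance equals $d(y\,s_kg_{\mathbf a}g_{\mathbf a'}^{-1}s_k^{-1},\,y')$.

With $s_k$ now fixed, choose a ball $B_k$ centred at $s_k$, and balls $C(\alpha)$ centred at $g_\alpha$ inside the parent cells. By compactness of $Y_k$, we may take them so small that
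\begin{equation}\label{small}
d(y\,s\,g_1\cdots g_n,\ y\,s_k\,g_{\mathbf a})\le2^{-k}
\end{equation}
whenever $y\in Y_k$, $s\in B_k$, $\mathbf a=(\alpha_1,\dots,\alpha_n)$ is simple, and $g_i\in C(\alpha_i)$. Finally, set $C(k,\beta)=B_k$ for $\beta\ne0\cdots0$, and let $C(k,0\cdots0)$ be a ball contained in $O_k$. This ends stage $k$.

The \emph{value} of a label $(j,\sigma)$ is the unique point of $\bigcap_{k\ge j}C(j,\sigma|_k)$. It depends continuously on $\sigma$. Let $X_n$ be the value of $(\ell_n,\sigma_n)$, and let $\mu$ be its law. Each $O_k$ has positive measure, so $\mu$ has full support.

\medskip
\noindent\emph{Separation.} Let $w,w'$ be the products of the values of two good sequences, of any lengths, whose levels are at most $k$. We claim that
\begin{equation}\label{sep}
d(x,x')\le d(xw,x'w')+\sum_{j=k_0}^k2^{1-j}\qquad\text{for all }x,x'\in Q.
\end{equation}
Note that this is automatic when $d(xw,x'w')\ge2$. We argue by induction on $k$. For $k=k_0-1$ both sequences are empty and there is nothing to prove. For the induction step, we may assume that the level $k$ occurs in the first sequence. Splitting at this label gives
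$$w=w_0\,s\,g_1\cdots g_n,$$
where $w_0$ comes from a good sequence with levels less than $k$, $s\in B_k$, and $g_i\in C(\alpha_i)$ for a simple sequence $\mathbf a$ in $I_k$. The point $y=xw_0$ is in $Y_k$. By (\ref{small}), $xw$ is within $2^{-k}$ of $ys_kg_{\mathbf a}$.

If the level $k$ does not occur in the second sequence, then $x'w'\in Y_k$, and (\ref{switch}) gives $d(xw,x'w')\ge2$. If it does occur, then in the same way $x'w'$ is within $2^{-k}$ of $y's_kg_{\mathbf a'}$, where $y'=x'w_0'$. When $\mathbf a\ne\mathbf a'$, (\ref{switch}) again gives $d(xw,x'w')\ge2$. When $\mathbf a=\mathbf a'$, right invariance gives
$$d(xw_0,x'w_0')=d(ys_kg_{\mathbf a},y's_kg_{\mathbf a})\le d(xw,x'w')+2^{1-k}.$$
The induction hypothesis for $w_0,w_0'$ then yields (\ref{sep}).

\medskip
\noindent\emph{A harmonic function.} Let $A\subseteq G$ be the set of products of the values of good sequences, and set
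$$h(g)=\E\,\limsup_{n\to\infty}\ \min\big(1,\,d(gS_n,A)\big).$$
This bounded function is $1$-Lipschitz by right invariance of $d$, and it is harmonic by the Markov property. On $\mathcal E_{k_0}$ every $S_n$ is in $A$, so $h(e)\le\eta_{k_0}$. As $G$ is connected and non-compact, there is $x$ with $d(x,e)=1$. On $\mathcal E_{k_0}$, inequality (\ref{sep}) gives $d(xS_n,A)\ge1-2^{2-k_0}$ for all $n$. Hence $h(x)\ge(1-\eta_{k_0})(1-2^{2-k_0})$. If $k_0$ was chosen large enough, $h$ is not constant.
\end{proof}

\noindent{\bf Remark.} A connected group of unipotent matrices of class at least $3$ has a non-central commutator, so it satisfies $(\mathbf B)$. The nilpotent counterexample thus rests only on (\ref{eta}) and Lemmas \ref{gen} and \ref{nonL}. By the results recalled in the introduction, the measure obtained there has singular powers and no moment of positive order.

\begin{proof}[Proof of Theorem \ref{TH1}]
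Let $K$ be a compact normal subgroup such that $G/K$ is a Lie group with no non-trivial compact normal subgroup. We apply Lemma \ref{dich} to $G/K$.

Suppose that $G/K$ satisfies $(\mathbf A)$. Then (iii) holds because $K$ is compact, and (i) holds by Corollary \ref{cpt}. To prove (ii), let $\mu$ be adapted and aperiodic, and let $M\subseteq G\times\Z$ be the closed subgroup generated by $\supp\mu\times\{1\}$. The closed subgroup $M_0=\{g,\ (g,0)\in M\}$ is normalized by $\supp\mu$, so it is normal in $G$. One of its cosets contains $\supp\mu$, so $M_0=G$. Thus $\mu\otimes\delta_1$ is adapted on $G\times\Z$. By Corollary \ref{cpt} and Lemma \ref{std}(c), $\mu$ is mixing.

Suppose that $G/K$ satisfies $(\mathbf B)$. Then (iii) fails. Take the measure on $G/K$ given by Lemma \ref{nonL}. Its $K$-invariant lift to $G$ has full support, and it is not Liouville since harmonic functions lift as well. So (i) fails, and (ii) fails by Lemma \ref{std}(b).
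\end{proof}

\section{Proof of Theorem \ref{TH2}}\label{sec3}

Now $G$ is the affine group of Theorem \ref{TH2}, and $Q$ is the given compact set. We keep the labels of the previous section, with $k_0$ so large that $2\eta_{k_0}\le\varepsilon$.

Let $\Gamma\subseteq G$ be the subgroup of maps $t\mapsto at+b$ with rational coefficients. The \emph{degree} $\chi:\Gamma\to\Z$ is the morphism sending such a map to the $2$-adic valuation of $a$. Each fibre of $\chi$ is dense in $G$. Let $D:t\mapsto2t$, and enumerate the elements of degree $1$ as $(\gamma_k)_{k\ge k_0}$, with $\gamma_{k_0}=D$. A \emph{test function} is a $1$-Lipschitz function from $G$ to $[-1,1]$.

All steps of the walk will have degree $1$. A step of high level hides the past by multiplying it by a random element $c$, but it stores the degree of $c$ as a time lag. Knowing the exact time will therefore reveal $c$, whereas harmonic functions will not detect it.

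We construct by induction finite sets $L_k\subseteq\chi^{-1}(1)$, $k\geq k_0$. Let $W_k$ be the finite set of products of at most $k^2$ elements of $\bigcup_{j<k}L_j$, including the empty product. We make four choices, in the following order.

\begin{enumerate}
\item Choose an integer $R_k\ge1$ such that $R_k\ge2^{k+1}\chi(c)$ for all $c$ in the sets $C_j$, $j<k$, chosen at earlier stages. Below, $r$ ranges over $\{0,\dots,R_k-1\}$.

\item Choose a finite non-empty set $C_k\subseteq\Gamma$ whose elements have positive degrees, any two of which differ by more than $R_k+k^2$, and such that
\begin{equation}\label{fol}
\Big|\frac1{|C_k|}\sum_{c\in C_k}\big(f(yc)-f(y'c)\big)\Big|\le2^{-k}
\end{equation}
for all test functions $f$ and all $y,y'$ of the form $\gamma_jwD^r$ with $j\le k$, $w\in W_k$.

This is possible because $G$ is amenable. There is a probability measure $\nu$ with $\norm{\delta_y*\nu-\nu}\le2^{-k-2}$ for these finitely many $y$. It is a weak limit of uniform measures on finite sets, whose points may be moved slightly into any prescribed fibres of $\chi$. Weak convergence is preserved by each left translation, and it is uniform over test functions.

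\item Choose a finite non-empty set $U_k$ of rational translations such that
\begin{equation}\label{folU}
|U_kz\,\triangle\,U_k|\le2^{-k}|U_k|
\end{equation}
for all $z=D^{-a}vD^av^{-1}$ with $v\in W_k$, $a=r+\chi(c)$, $c\in C_k$. These commutators form a finite set of rational translations, so a long arithmetic progression will do.

\item Set $N_k=\{D^{-n},\ 0\le n\le k^2\}$, and consider the compact set and the finite set
$$Y_k=\bigcup_rQ\,W_k\,D^r\,C_k,\qquad Z_k=\bigcup_{r,\ c\in C_k}U_k\,D^{-r-\chi(c)}\,W_k\,N_k.$$
Choose $s_k\in\Gamma$ of degree $1$ such that
\begin{equation}\label{switch2}
(y,z)\mapsto ys_kz\ \text{ is injective on }Y_k\times Z_k,\text{ with image disjoint from }QW_kN_k.
\end{equation}
For this, take a rational $t_0$ fixed by no element $g=zz'^{-1}$ with $z\ne z'$ in $Z_k$, and let $s(t)=2\cdot3^n(t-t_0)$. As $n\to\infty$, both $s$ and $sgs^{-1}$ leave every compact set, since $sgs^{-1}(0)=2\cdot3^n(g(t_0)-t_0)$. So $s_k=s$ works for large $n$.
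\end{enumerate}

Let $\rho_k$ be the law of
\begin{equation}\label{step}
D^r\,c\,s_k\,u\,D^{-r-\chi(c)},
\end{equation}
where $r$, $c\in C_k$ and $u\in U_k$ are uniform and independent. This element has degree $1$. We end stage $k$ by setting $L_k=\supp\rho_k\cup\{\gamma_k\}$.

Given the labels, the steps $X_n$ are drawn independently as follows. If $\ell_n=k$ and $\sigma_n|_k=0\cdots0$, then $X_n=\gamma_k$. If $\ell_n=k$ and $\sigma_n|_k\neq0\cdots0$, then $X_n$ is given by (\ref{step}). The $X_n$ are independent with a common law $\mu$. It gives positive mass to every $\gamma_k$, so it has full support.

\begin{lemma}\label{liou}
The measure $\mu$ is Liouville.
\end{lemma}

\begin{proof}
We first show that a power of $D$ can be moved across a step of high level. For $v\in W_k$, let $\rho_{k,v}$ be the law of $D^rc\,s_k\,u\,v\,D^{-r-\chi(c)}$. With $a$ and $z$ as in (\ref{folU}), we have $uD^{-a}v=(uz)vD^{-a}$. Hence
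\begin{equation}\label{c1}
\norm{\rho_k*\delta_v-\rho_{k,v}}\le2^{-k},
\end{equation}
and the same bound holds conditionally on $(r,c)$. Conjugating $\rho_{k,v}$ by $D^b$ amounts to replacing $r$ by $r+b$. So, if $b$ is the degree of an element of some $C_j$ with $j<k$,
\begin{equation}\label{c2}
\norm{\rho_{k,v}*\delta_{D^b}-\delta_{D^b}*\rho_{k,v}}\le2b/R_k\le2^{-k}.
\end{equation}

Let $h$ be a harmonic test function. For $x\in G$ and $b\ge1$, we have
$$\mu(D)^b\,\E|h(xS_nD^b)-h(xS_n)|^2\le\E|h(xS_{n+b})-h(xS_n)|^2.$$
The right-hand side equals $\E h(xS_{n+b})^2-\E h(xS_n)^2$, so it is summable in $n$. Thus, almost surely,
\begin{equation}\label{mart}
M(x):=\lim_nh(xS_n)=\lim_nh(xS_nD^b)\qquad\text{for all }b\ge1.
\end{equation}

Let $x,x'\in\chi^{-1}(1)$, and let $k$ be so large that both are among $\gamma_{k_0},\dots,\gamma_k$. Let $n_1<n_2<\cdots$ be the times at which the level is at least $k$ and exceeds all previous levels. Let $k_1<k_2<\cdots$ be the levels at these times. Write
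$$S_{n_{m+1}-1}=w\,X_{n_1}v_1\,X_{n_2}v_2\cdots X_{n_m}v_m,$$
where $w$ and the $v_i$ are the products of the intervening steps. Let $\mathcal F$ be the $\sigma$-algebra generated by all labels and all steps other than the $X_{n_i}$. On the event $\mathcal E_k\in\mathcal F$, we have $w\in W_{k_1}$ and $v_i\in W_{k_i}$, and the $X_{n_i}$ are conditionally independent with laws $\rho_{k_i}$.

Work on $\mathcal E_k$, conditionally on $\mathcal F$. Let $(r,c,u)$ be the triple defining $X_{n_1}$, and set $b=\chi(c)$. In the product $S_{n_{m+1}-1}D^b$, first condition on $(r,c)$ and apply (\ref{c1}) to each factor $X_{n_i}v_i$. Then use (\ref{c2}) to move $D^b$ to the left across the factors $i=m,\dots,2$. It cancels the term $D^{-\chi(c)}$ of the first factor. The total error is at most $2\sum_{j\ge k}2^{-j}=2^{2-k}$. Up to this error in total variation, $S_{n_{m+1}-1}D^b$ therefore has the law of
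$$w\,D^r\,c\,g,\qquad g=s_{k_1}\,u\,v_1\,D^{-r}\,\xi_2\cdots\xi_m,$$
where the $\xi_i$ have laws $\rho_{k_i,v_i}$, and $r,c,u,\xi_2,\dots,\xi_m$ are independent.

Now $c$ is independent of $(r,g)$, and $y\mapsto h(yg)$ is a test function by right invariance of $d$. So (\ref{fol}) applies at level $k_1$ with $y=xwD^r$ and $y'=x'wD^r$. Letting $m\to\infty$ and using (\ref{mart}), we find
$$\big|\E[M(x)-M(x')\,|\,\mathcal F]\big|\le2\cdot2^{2-k}+2^{-k}\qquad\text{on }\mathcal E_k.$$
Hence $|h(x)-h(x')|\le9\cdot2^{-k}+2\eta_k$. Letting $k\to\infty$ shows that $h$ is constant on the dense set $\chi^{-1}(1)$, and so on $G$. We conclude by Lemma \ref{std}(a).
\end{proof}

Call \emph{good word} a product of steps that may be drawn from a good sequence of labels. The degree of a good word $w$ is its number of steps. We set $\overline w=wD^{-\chi(w)}$.

\begin{lemma}\label{decode}
Let $w,w'$ be good words and $x,x'\in Q$. If $x\overline w=x'\overline{w'}$, then $x=x'$.
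\end{lemma}

\begin{proof}
This is clear if both words are empty. We argue by induction on the highest level $k$ occurring in either word, say in $w$. Splitting at this step gives
$$w=w_0\,D^rc\,s_k\,u\,D^{-r-\chi(c)}\,v,$$
where $w_0,v\in W_k$ and $w_0$ is a good word with levels less than $k$. Then $x\overline w=ys_kz$, with
$$y=xw_0D^rc\in Y_k,\qquad z=uD^{-r-\chi(c)}vD^{-\chi(w)}\in Z_k.$$
If the level $k$ did not occur in $w'$, then $x'\overline{w'}$ would lie in $QW_kN_k$, contrary to (\ref{switch2}). So $x'\overline{w'}=y's_kz'$ has a decomposition of the same form, and (\ref{switch2}) gives $y=y'$ and $z=z'$.

Since $\chi(w)=\chi(w_0)+1+\chi(v)$, the equality $\chi(z)=\chi(z')$ reads
$$\chi(c)+r+\chi(w_0)=\chi(c')+r'+\chi(w_0').$$
The degrees of distinct elements of $C_k$ differ by more than $R_k+k^2$. Hence $c=c'$ and $r+\chi(w_0)=r'+\chi(w_0')$. Multiplying $y=y'$ on the right by $c^{-1}D^{-r-\chi(w_0)}$ gives $x\overline{w_0}=x'\overline{w_0'}$, and the induction hypothesis applies.
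\end{proof}

\begin{proof}[Proof of Theorem \ref{TH2}]
The measure $\mu$ has full support, and it is Liouville by Lemma \ref{liou}. Write $\mu^n=\mu_n'+\mu_n''$, where $\mu_n'=\PP(S_n\in\cdot\,,\ \mathcal E_{k_0})$. Then $\norm{\mu_n''}\le\eta_{k_0}$, and $\mu_n'$ is carried by the countable set $A_n$ of good words of degree $n$.

Let $\phi$ be a finite signed measure carried by $Q$. Its positive and negative parts are carried by disjoint Borel sets $Q^+,Q^-\subseteq Q$. By Lemma \ref{decode}, the sets $Q^+A_n$ and $Q^-A_n$ are disjoint. So no cancellation occurs in $\phi*\mu_n'$, and
$$\norm{\phi*\mu^n}\ge\norm{\phi}\,\norm{\mu_n'}-\norm{\phi}\,\norm{\mu_n''}\ge(1-2\eta_{k_0})\norm{\phi}\ge(1-\varepsilon)\norm{\phi}.$$
\end{proof}

\end{document}
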